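# Rossi's bound in every dimension, and the depth of tangent cones beyond Sally's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rossi proved that $r_J(I)\le e_1-e_0+\lambda(R/I)+1$ for $\mathfrak m$-primary ideals in Cohen–Macaulay local rings of dimension at most two. The same bound has been conjectured in all dimensions. We prove the conjecture in characteristic zero and in explicitly large characteristic. The same method proves the Eisenbud–Goto inequality for reduction numbers of projective varieties. We also answer negatively the question whether $\lambda(I^2/JI)=2$ forces the associated graded ring to have depth at least $d-2$. The depth can be zero in every dimension, even for $I=\mathfrak m$.

## 1. Known results and new results

Let $(R,\mathfrak m,k)$ be a Cohen–Macaulay local ring of dimension $d\ge1$ with $k$ infinite. Let $I$ be an $\mathfrak m$-primary ideal and $J=(x_1,\dots,x_d)$ a minimal reduction. Write $G(I)=\bigoplus I^n/I^{n+1}$ and
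$$\lambda(R/I^n)=e_0\binom{n+d-1}{d}-e_1\binom{n+d-2}{d-1}+\cdots\qquad(n\gg0).$$
The reduction number $r_J(I)$ is the least $r$ with $I^{r+1}=JI^r$, and $r(I)=\min_J r_J(I)$. Equivalently, $r_J(I)$ is the top degree of a minimal generator of the fiber cone $\mathcal F=\bigoplus I^n/\mathfrak mI^n$ over the Noether normalization given by $J$. Put
$$s=e_1-e_0+\lambda(R/I)=e_1-\lambda(I/J).$$

How far do numerical invariants control $G(I)$ and $\mathcal F$? Huckaba and Marley [HM] gave criteria for $G(I)$. Jayanthan and Verma [JV] gave criteria for $\mathcal F$, assuming $\operatorname{depth}G(I)\ge d-1$. We treat three problems in which no depth hypothesis is available.

### Rossi's conjecture

Rossi [R] proved $r_J(I)\le s+1$ for $d\le2$. The conjecture that this holds for all $d$ has been open already for $d=3$; see [MS, SY1, SY2]. It was known in the following cases:

- $\operatorname{depth}G(I)\ge d-2$ [RV2, Theorem 4.3];
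- $s\le1$ (see [GNO]);
- the Ratliff–Rush filtration behaves well modulo a superficial sequence of length $d-2$ [SY2].

When $\operatorname{depth}G(I)\ge d-3$, Mandal and Saloni [MS] proved $r_J(I)\le s+1+e_2(e_2-1)-e_3$. This was improved for integrally closed ideals in [SY1].

**Theorem A.** *Let $d$ be arbitrary.*

1. *If $R$ contains a field of characteristic $0$ or $p>s$, then for every minimal reduction $J$,*
$$r_J(I)\le e_1-e_0+\lambda(R/I)+1 .$$
2. *If $\operatorname{char}k=p>s+1$, then $r(I)\le s+1$, whether or not $R$ contains a field.*

We do not settle the conjecture in the remaining small characteristics, nor for every individual $J$ in mixed characteristic.

### The Eisenbud–Goto inequality

Let $A$ be a standard graded domain over an algebraically closed field, of degree $e$ and codimension $c=\dim_kA_1-\dim A$. Eisenbud and Goto [EG] conjectured that $\operatorname{reg}A\le e-c$. McCullough and Peeva [MP] showed that $\operatorname{reg}A$ is not bounded by any polynomial in $e$.

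Reduction numbers are bounded above by the regularity, so the inequality $r(A)\le e-c$ is known whenever the conjecture holds. It is also known for simplicial toric rings [HS]. For general $A$, Vasconcelos [V2] proved $r(A)\le e-1$ in characteristic zero.

**Theorem B.** *Suppose the characteristic is $0$ or $p\ge e-c$. Then $A_{e-c+1}\subseteq J$ for every ideal $J$ generated by a linear system of parameters. That is, $r_J(A)\le e-c$.*

This applies in particular to fiber cones that are domains. Theorems A and B are both sharp. For $e\ge3$, the monomials $u^e,u^{e-1}v,uv^{e-1},v^e$ have reduction number $e-2$ with respect to $(u^e,v^e)$. They generate an algebra with $c=2$, and an ideal with $s=e-3$ in the $e$-th Veronese subring of $k[u,v]$.

### Depth beyond Sally's theorem

Let $e=e_0(\mathfrak m)$. Then $\mu(\mathfrak m)=e+d-1-\lambda(\mathfrak m^2/J\mathfrak m)$. Sally [S] proved that $G(\mathfrak m)$ is Cohen–Macaulay when $\mu(\mathfrak m)=e+d-1$. She conjectured that its depth is at least $d-1$ when $\mu(\mathfrak m)=e+d-2$. This was proved by Rossi and Valla [RV1] and by Wang [W].

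The next case asks whether $\lambda(I^2/JI)=2$ implies $\operatorname{depth}G(I)\ge d-2$. It is recorded as open in [OR], where a special case is proved. An example of Wang [CPR, Example 3.10] attains $d-2$.

**Theorem C.** *For every $d\ge3$ and every infinite field $k$, there is a $d$-dimensional Cohen–Macaulay local ring, essentially of finite type over $k$, with*
$$e=2d+2,\qquad \mu(\mathfrak m)=e+d-3,\qquad \lambda(\mathfrak m^2/J\mathfrak m)=2,\qquad \operatorname{depth}G(\mathfrak m)=0 .$$

### Method

The number $s$ is the multiplicity of Vasconcelos's Sally module $\bigoplus I^{n+1}/J^nI$ [V1]. Bounding reduction numbers by the Cayley–Hamilton theorem and polarization is also his idea [V2]. The obstacle is that $I$ does not act on the Sally module in degree one.

Our main observation is that the Sally module splits off from $IR[It]$ once we forget the $R$-module structure and keep only the action of $k[x_1t,\dots,x_dt]$. Multiplication by an element of $It$ can then be compressed to this summand.

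By *polarization* we mean that if $q!$ is invertible, the $q$-th power of an ideal is generated by $q$-th powers of its elements. This follows from
$$q!\,a_1\cdots a_q=\sum_{T\subseteq\{1,\dots,q\}}(-1)^{q-|T|}\Big(\sum_{i\in T}a_i\Big)^q .$$

## 2. Compression, and the proof of Theorem A(1)

**Lemma 1.** *Let $B$ be a standard graded polynomial ring over a field, and let $N=F\oplus S$ be a direct sum of graded $B$-modules. Suppose that $F$ is generated in degrees $\le m$, and that $S$ is finitely generated and torsion-free of rank $\sigma$. Then every $B$-linear map $a:N\to N$ of degree one satisfies*
$$a^\sigma N_{m+1}\subseteq B_+N .$$

*Proof.* We have $F_n\subseteq B_+N$ for $n>m$. This settles the case $\sigma=0$, where $S=0$.

Otherwise let $C:S\to S$ be $a$ followed by the projection onto $S$. Let
$$T^\sigma+b_1T^{\sigma-1}+\dots+b_\sigma$$
be its characteristic polynomial on $S\otimes_B\operatorname{Frac}B$. Since $S$ is finitely generated, $C$ is integral over $B$, and hence so are its eigenvalues. As $B$ is normal, $b_i\in B$.

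Compute the matrix of $C$ in a basis consisting of homogeneous elements of $S$. Its principal $i\times i$ minors are homogeneous of degree $i$, so $b_i\in B_i$. Since $S$ is torsion-free, the Cayley–Hamilton identity holds on $S$. Therefore $C^\sigma S\subseteq B_+S$.

For $z\in S_n$ with $n>m$, we have $az-Cz\in F_{n+1}\subseteq B_+N$. Since $a$ preserves $B_+N$, induction gives $a^iz\equiv C^iz\pmod{B_+N}$ for all $i$. Thus $a^\sigma S_{m+1}\subseteq B_+N$. Also $a^\sigma F_{m+1}\subseteq B_+N$. ∎

We prove a statement stronger than Theorem A(1). Let $R=I_0\supseteq I_1\supseteq\cdots$ be ideals with $II_n\subseteq I_{n+1}$ for all $n$ and $I_{n+1}=JI_n$ for $n\gg0$. Define $e_1(I_\bullet)$ from the function $\lambda(R/I_n)$ as above. For $m\ge0$ put
$$s_m=e_1(I_\bullet)-\sum_{j=1}^m\lambda\big((I_j+J)/J\big).$$

**Theorem 2.** *Suppose $R$ contains a field, of any characteristic. Then $s_m\ge0$, and*
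$$a^{s_m}I_{m+1}\subseteq JI_{m+s_m}\qquad\text{for all }a\in I.$$
*If $s_m!$ is invertible, then $I^{s_m}I_{m+1}\subseteq JI_{m+s_m}$.*

*Proof.* We may complete $R$ and choose a coefficient field $k$. Since $R$ is Cohen–Macaulay, it is finite and free over $P=k[[x_1,\dots,x_d]]$.

Choose $k$-subspaces $W_j\subseteq I_j$, for $0\le j\le m$, such that $W_j\oplus\dots\oplus W_m$ maps isomorphically onto $(I_j+J)/J$ for each $j$. Every element of $R$ then has a unique expansion
$$\sum_{\alpha\in\mathbb N^d}\ \sum_{j=0}^m x^\alpha w_{\alpha,j},\qquad w_{\alpha,j}\in W_j .$$
Give the term $x^\alpha w_{\alpha,j}$ the weight $|\alpha|+j$. Let $F_n$ be the $k$-space of elements having only terms of weight $\ge n$. Let $U_n$ be the space of elements having only terms of weight $<n$. Then
$$R=F_n\oplus U_n,\qquad F_n\subseteq I_n,\qquad x_iF_n\subseteq F_{n+1},\qquad x_iU_n\subseteq U_{n+1}.$$
Hence, over the polynomial ring $B=k[x_1t,\dots,x_dt]$, we have a decomposition
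$$N:=\bigoplus_{n\ge0}I_nt^n=F\oplus S,\qquad F=\bigoplus F_nt^n,\qquad S=\bigoplus(I_n\cap U_n)t^n .$$
Note that $(B_+N)_n=JI_{n-1}t^n$. We check the hypotheses of Lemma 1.

*$F$ is generated in degrees $\le m$.* A term of weight $>m$ has $\alpha\ne0$. So $F_n=\sum_ix_iF_{n-1}$ for $n>m$.

*$S$ is finitely generated.* Each $S_n$ is finite-dimensional, and $N/B_+N$ vanishes in large degrees.

*$S$ is torsion-free.* It lies in $R[t]$, which is free over the domain $P[t]\supseteq B$.

*$S$ has rank $s_m$.* We have
$$\dim_kS_n=\dim_kU_n-\lambda(R/I_n),\qquad \dim_kU_n=\sum_{j=0}^m\dim_kW_j\binom{n-j+d-1}{d}\quad(n\gg0).$$
Moreover,
$$\sum_j\dim W_j=e_0,\qquad \sum_jj\dim W_j=\sum_{j=1}^m\lambda((I_j+J)/J).$$
The terms of degree $d$ cancel, leaving $\dim_kS_n=s_m\,n^{d-1}/(d-1)!$ plus lower terms.

Apply Lemma 1 to multiplication by $at$. This gives the first inclusion, and polarization gives the second. ∎

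Take $I_n=I^n$. Whenever $s_m!$ is invertible, Theorem 2 gives
$$r_J(I)\le m+e_1-\sum_{j=1}^m\lambda\big((I^j+J)/J\big).\tag{1}$$
The case $m=1$ is **Theorem A(1)**. ∎

Inequality (1) is strongest when $m$ is the largest integer with $I^m\not\subseteq J$. Then $s_m$ is exactly the defect in the Huckaba–Marley criterion for $G(I)$ to be Cohen–Macaulay.

Theorem 2 also applies to the coefficient $g_1$ of $\lambda(R/\mathfrak mI^n)$ studied in [JV]. For $I_n=\mathfrak mI^{n-1}$ $(n\ge1)$, one has $e_1(I_\bullet)=e_0+g_1$ and $s_1=g_1+1$. So if $R\supseteq\mathbb Q$, then
$$\mathfrak mI^{g_1+2}=\mathfrak mJI^{g_1+1}.$$
The case $g_1=-1$ is in [JV, Proposition 6.1].

## 3. Proof of Theorem B

We may assume $c\ge1$, and then $d=\dim A\ge2$. Write $J=(x_1,\dots,x_d)$ and $B=k[x_1,\dots,x_d]$. Extend the $x_i$ to a basis of $A_1$ by elements $y_1,\dots,y_c$.

**Lemma 3.** *The elements $1,y_1,\dots,y_c$ freely generate a graded direct summand of the $B$-module $A$.*

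*Proof in characteristic $p$.* By [HH, Theorem 5.15], $A$ has an integral $\mathbb N$-graded extension domain $A^{+\mathrm{gr}}$ on which $x_1,\dots,x_d$ is a regular sequence. Hence $A^{+\mathrm{gr}}$ is $B$-free, and any homogeneous lift of a $k$-basis of $A^{+\mathrm{gr}}/B_+A^{+\mathrm{gr}}$ is a $B$-basis.

Its degree zero part is $k$, so $(B_+A^{+\mathrm{gr}})_1=B_1$. Thus $1,y_1,\dots,y_c$ are part of such a basis. Restrict the corresponding projection to $A$.

*Proof in characteristic $0$.* Let $\pi:\widetilde X\to X=\operatorname{Proj}A$ be a resolution of singularities, and put $L=\pi^*\mathcal O_X(1)$. Since $L$ is nef and big, Kawamata–Viehweg vanishing [L, Theorem 4.3.1] gives
$$H^i(\widetilde X,L^{-j})=0\qquad(i<d-1,\ j\ge1).$$
Consider the exact Koszul complex of $x_1,\dots,x_d$:
$$0\to L^{1-d}\to\cdots\to(L^{-1})^{\binom d2}\to\mathcal O_{\widetilde X}^{\,d}\to L\to0 .$$
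Because $H^i(L^{-i})=0$ for $1\le i\le d-2$, the iterated connecting map $H^0(L)\to H^{d-1}(L^{1-d})$ has kernel $\sum x_iH^0(\mathcal O_{\widetilde X})=B_1$.

On $X$, the corresponding map sends $y\in A_1$ to
$$\pm y\eta\in H^{d-1}(X,\mathcal O_X(1-d))=H^d_{B_+}(A)_{1-d},\qquad \eta=[1/(x_1\cdots x_d)].$$
These maps are compatible with pullback. Hence $y_1\eta,\dots,y_c\eta$ are linearly independent.

By graded local duality, the pairing
$$\operatorname{Hom}_B(A,B)_{-1}\times H^d_{B_+}(A)_{1-d}\to H^d_{B_+}(B)_{-d}=k\eta$$
is perfect. So there are $B$-linear maps $\phi_1,\dots,\phi_c:A\to B$ of degree $-1$ with $\phi_i(y_j)=\delta_{ij}$. For degree reasons $\phi_i(1)=0$.

Put $\phi_0=\frac1e\operatorname{Tr}:A\to B$. The matrix of $(\phi_0,\dots,\phi_c)$ on $(1,y_1,\dots,y_c)$ is unitriangular, which gives the splitting. ∎

Thus $A=F\oplus S$, where $F$ is free of rank $c+1$ and generated in degrees $\le1$. The summand $S\subseteq A$ is finitely generated and torsion-free of rank $e-c-1$. Lemma 1 gives $a^{e-c-1}A_2\subseteq J$ for all $a\in A_1$. Polarization gives $A_{e-c+1}\subseteq J$. ∎

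## 4. Proof of Theorem A(2)

Without a coefficient field, the splitting of Section 2 is unavailable. We replace it by a filtration.

Fix $J$ and $a\in I$. Put
$$\mathcal P=R[X_1,\dots,X_d,Y],\qquad \mathfrak p=\mathfrak m\mathcal P,\qquad \Sigma=\mathcal P/\mathfrak p=k[X,Y].$$
Make $\Omega=R[t,Y]$ a graded $\mathcal P$-module by letting $X_i$ act as $x_it$. It has finitely generated submodules
$$H=\Big(\bigoplus_{n\ge0} J^{n+1}t^n\Big)[Y]\ \subseteq\ F=\Big(\bigoplus_{n\ge0} J^nIt^n\Big)[Y]\ \subseteq\ N=\Big(\bigoplus_{n\ge0} I^{n+1}t^n\Big)[Y].$$
Let $\theta=Y-at$ and $K=\{z\in\Omega:\theta z\in F\}$. Clearly $H\subseteq K$. Since $\theta$ is monic in $Y$, it acts injectively on $\Omega/N$, so $K\subseteq N$.

**Proposition 4.** *$K_{\mathfrak p}$ is generated by homogeneous elements of $K$ of degree at most $s$.*

*Proof.* **Step 1: a filtration.** Set $J^l=R$ for $l\le0$. The submodules $(\bigoplus_{n\ge0}J^{n-i}t^n)[Y]$, for $i\ge-1$, start at $H$ and exhaust $\Omega$. Since $J$ is generated by a regular sequence, their successive quotients are $(R/J)[X,Y](-i)$ for $i\ge0$. The first quotient contains $F/H=(I/J)[X,Y]$.

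Refining by composition series of $R/J$, we get an exhaustive chain
$$H=L_0\subset L_1\subset\cdots,\qquad L_j/L_{j-1}\cong\Sigma(-m_j),\quad m_j\ge0,$$
which passes through $F$. Hence $\operatorname{Ass}(\Omega/F)\subseteq\{\mathfrak p\}$. As $\theta$ embeds $\Omega/K$ in $\Omega/F$, we also have $\operatorname{Ass}(\Omega/K)\subseteq\{\mathfrak p\}$.

Let $\mathfrak a_j\subseteq\Sigma$ be the image of $K\cap L_j$ in $L_j/L_{j-1}$. The set $\Gamma=\{j:\mathfrak a_j\ne0\}$ is finite. For $j\in\Gamma$, let $g_j$ be the greatest common divisor of $\mathfrak a_j$. We use the same symbol for a homogeneous lift to $\mathcal P$.

**Step 2: a degree count.** For a finitely generated graded $\mathcal P$-module $M$ killed by a power of $\mathfrak m$, write
$$\sum_n\lambda(M_n)T^n=\frac{h(T)}{(1-T)^{d+1}},\qquad \rho(M)=h(1),\qquad\delta(M)=h'(1).$$
Both $\rho$ and $\delta$ are additive, and $\delta(M(1))=\delta(M)-\rho(M)$. If $\dim M\le d$ then $\delta(M)\le0$, with equality if $\dim M\le d-1$. In particular, $\delta(\mathfrak a_j(-m_j))=m_j+\deg g_j$ for $j\in\Gamma$.

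We have $\delta(F/H)=0$. We also have $\rho(N/F)=s$, because
$$\lambda(R/J^nI)=e_0\binom{n+d}{d}-\lambda(I/J)\binom{n+d-1}{d-1}.$$
Consider the exact sequence
$$0\to K/H\to N/H\xrightarrow{\ \theta\ }(N/F)(1)\to Q\to0 .$$
The module $N/\theta N\cong\bigoplus I^{n+1}t^n$ is finite over $R[X]$. So $Q$ is finite over $R[X]$, and $\dim Q\le d$. Therefore
$$\sum_{j\in\Gamma}(m_j+\deg g_j)=\delta(K/H)=s+\delta(Q)\le s.\tag{2}$$

**Step 3: constructing generators.** Call a finitely generated $\mathcal P$-module *small* if its support is a subset of codimension at least two in $\operatorname{Spec}\Sigma$. Fix $q$ with $N\subseteq L_q$. For $i\le q$ put $M_i=K+L_i$, and let $M_i^*/M_i$ be the largest small submodule of $L_q/M_i$. These modules are graded. Step 1 gives $M_0^*=K$, and $M_i/M_{i-1}\cong\Sigma/\mathfrak a_i$ up to shift. We claim:

- (a) if $i\in\Gamma$, then $g_iM_i^*\subseteq M_{i-1}^*$;
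- (b) if $i\notin\Gamma$, then $M_i^*=L_i+M_{i-1}^*$.

For (a), localize at a prime of $\Sigma$ of height at most one. There $M_i^*=M_i$ and $\mathfrak a_i=(g_i)$. Hence $(g_iM_i^*+M_{i-1})/M_{i-1}$ is small.

For (b), note that $M_i/M_{i-1}\cong\Sigma$ has no nonzero small submodule. So there is an exact sequence
$$0\to\Sigma\to M_i^*/M_{i-1}^*\to C\to0,$$
where $C=M_i^*/(L_i+M_{i-1}^*)$ is small. The annihilator of $C$ contains a $\Sigma$-regular sequence of length two, so $\operatorname{Ext}^1_{\mathcal P}(C,\Sigma)=0$. Thus $C$ embeds in $L_q/M_{i-1}^*$, which has no nonzero small submodule. Hence $C=0$.

Now let $j\in\Gamma$. Start with an element of $L_j$ of degree $m_j$ that generates $L_j/L_{j-1}$. For $i=j,j-1,\dots,1$, move it from $M_i^*$ into $M_{i-1}^*$ as follows. If $i\in\Gamma$, multiply it by $g_i$. If $i\notin\Gamma$, so that $i<j$, subtract a suitable homogeneous element of $L_i$.

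The result is an element $z_j\in K\cap L_j$ with nonzero image in $L_j/L_{j-1}$. By (2), $\deg z_j\le s$. Since $\Sigma_{\mathfrak p}$ is a field, the $z_j$ generate $(K/H)_{\mathfrak p}$. Finally, $H$ is generated in degree zero. ∎

*Proof of Theorem A(2).* Let $K'\subseteq K$ be generated by the elements of degree $\le s$. The module $F/\theta K$ embeds in $N/\theta N$, so it is killed by a polynomial monic in $Y$. It therefore vanishes at $\mathfrak p$. By Proposition 4,
$$Z=(F/\theta K')\otimes_Rk$$
is a torsion $\Sigma$-module.

Since $J^n=\operatorname{Sym}^nJ$, the module $H$ has generators $\varepsilon_i$ in degree zero, with relations $x_i\varepsilon_j-x_j\varepsilon_i$ and $X_i\varepsilon_j-X_j\varepsilon_i$. The module $F/H$ has generators and relations in degree zero. Hence $Z$ is generated in degree zero, with relations in degrees $\le s+1$.

For general $\tau\in k^d$, the $k[Y]$-module $Z/\sum_i(X_i-\tau_iY)Z$ has finite length. It is therefore a direct sum of modules $k[Y]/(Y^l)$ with $l\le s+1$, and it vanishes in degree $s+1$. The substitution $Y\mapsto at$ induces maps $Z_n\to\mathcal F_{n+1}$, surjective for $n=0$. So, for general $\tau$,
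$$\bar a^{\,s+1}\mathcal F_1\subseteq V_\tau:=\sum_i(\bar x_i-\tau_i\bar a)\,\mathcal F_{s+1}.$$

Now choose $J$, independently of $a$, to maximize $\dim_kV_0=\dim_k\sum\bar x_i\mathcal F_{s+1}$ among all minimal reductions. For general $\tau$, the elements $\bar x_i-\tau_i\bar a$ form a system of parameters of $\mathcal F$, so they come from a minimal reduction. By semicontinuity of rank,
$$\dim(V_0+\bar a^{\,s+1}\mathcal F_1)\le\dim(V_\tau+\bar a^{\,s+1}\mathcal F_1)=\dim V_\tau\le\dim V_0 .$$
Thus $\bar a^{\,s+1}\mathcal F_1\subseteq V_0$ for every $a\in I$. Polarization gives $\mathcal F_{s+2}=V_0$. By Nakayama's lemma, $I^{s+2}=JI^{s+1}$. ∎

## 5. Proof of Theorem C

Put $n=d-1\ge2$ and $B=k[x_1,\dots,x_{n-1},v,w]$. Set $x_n=w$. Choose distinct $c_1,\dots,c_n\in k$. In $P=B[y]$ define
$$u_j=v+c_jw,\qquad t_j=y-x_j,\qquad \mathfrak p_j=(t_j,u_j),\qquad f=t_1\cdots t_n .$$
The forms $t_1,\dots,t_n,v,w$ are a basis of $P_1$. For $g\in P$, write $g(x_j)\in B$ for the result of substituting $y=x_j$.

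Consider the graded $B$-algebras
$$D=P[z]/(z^2),\qquad E=\big(B[\epsilon]/(\epsilon^2)\big)^n,$$
where $\deg\epsilon=0$ and all other variables have degree one. Define a graded $B$-algebra map
$$\varphi:D\to E,\qquad \varphi(y)=(x_j+w\epsilon)_j,\qquad\varphi(z)=(u_j\epsilon)_j .$$
The element $\varphi(y)$ is a nonzerodivisor of $E$.

**Lemma 5.** *There is $\xi\in E_{2n-2}$ with $\xi\notin\varphi(D)$ and $\varphi(D_1)\,\xi\subseteq\varphi(D)$.*

*Proof.* Put $\delta_j=w\prod_{i\ne j}(x_j-x_i)$. This is nonzero and does not involve $v$, so it is prime to $u_j$. For $b\in P$ set
$$\xi(b)=(b(x_1)\,\delta_1\epsilon,\,0,\dots,0).$$
We claim that
$$\xi(b)\in\varphi(D)\iff b\in\mathfrak b:=\mathfrak p_1+(\mathfrak p_2\cap\dots\cap\mathfrak p_n).\tag{3}$$

The elements of $D$ that map into $\epsilon E$ are those of the form $gf+hz$ with $g,h\in P$. For these,
$$\varphi(gf+hz)=\big((g(x_j)\delta_j+h(x_j)u_j)\,\epsilon\big)_j .$$
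If this equals $\xi(b)$, reducing the $j$-th coordinate modulo $u_j$ gives $g-b\in\mathfrak p_1$ and $g\in\mathfrak p_j$ for $j\ge2$.

Conversely, given such a $g$, we have $\xi(b)-\varphi(gf)=(b_j\delta_ju_j\epsilon)_j$ for some $b_j\in B$. This equals $\varphi(hz)$ with $h=w\sum_jb_jf/t_j$. So (3) holds.

Take $\xi=\xi(w^{n-2})$, which has degree $2n-2$. Setting $t_1=\dots=t_n=0$ maps $\mathfrak b$ into the ideal $(u_1,\,u_2\cdots u_n)$ of $k[v,w]$. That ideal does not contain $w^{n-2}$, since its second generator has degree $n-1$. Hence $\xi\notin\varphi(D)$.

Modulo $\mathfrak p_1$, we have $\mathfrak p_j=(t_j,w)$ for $j\ge2$. So $\mathfrak b\supseteq\mathfrak p_1+\mathfrak p_2\cdots\mathfrak p_n$ contains $w^{n-1}$ and $t_jw^{n-2}$ for $j\ge2$, as well as $t_1$ and $u_1$. Therefore $P_1w^{n-2}\subseteq\mathfrak b$. By (3), $\varphi(l)\xi=\xi(lw^{n-2})\in\varphi(D)$ for all $l\in P_1$. Finally, $\varphi(z)\xi=0$. ∎

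**The ring.** Let $\iota:D\to D/(y^2)\times E$ be the map $g\mapsto(\bar g,\varphi(g))$. Define the graded subring
$$T=\iota(D)+\big(0\times\varphi(y^2)E\big).$$
Put $\mathfrak m=T_+$ and $J=B_+T$. We show that $R=T_{\mathfrak m}$ has the required properties.

The first projection gives an exact sequence of $B$-modules
$$0\to E(-2)\to T\to D/(y^2)\to0 .$$
So $T$ is $B$-free, and hence Cohen–Macaulay of dimension $d$. It has a basis consisting of $1$, the two linear forms $\iota(y),\iota(z)$, and $2n+1$ elements of degree two. The last group can be chosen to include $\iota(yz)$ and $\iota(y^2)$.

In particular, $T_0=k$, $T_1=\iota(D_1)$, and $T_i=B_{i-2}T_2$ for $i\ge2$. It follows that
$$\mathfrak m^i=\iota(D_i)\oplus T_{>i},\qquad J\mathfrak m^i=B_1\,\iota(D_i)\oplus T_{>i+1}\qquad(i\ge1).\tag{4}$$

**Its invariants.** The submodule $\iota(D)\subseteq T$ is finite over $B$. So (4) shows that $J$ is a reduction of $\mathfrak m$, and
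$$e=\lambda(T/J)=2n+4=2d+2 .$$
Again by (4), $\mathfrak m^2/J\mathfrak m$ has basis $\iota(y^2),\iota(yz)$. Thus $\lambda(\mathfrak m^2/J\mathfrak m)=2$ and $\mu(\mathfrak m)=e+d-3$.

**Its tangent cone.** Let $\zeta=(0,\varphi(y^2)\xi)\in T_{2n}$. We have $\iota(D)\cap(0\times E)=0\times\varphi(y^2D)$, and $\varphi(y^2)$ is a nonzerodivisor. Lemma 5 therefore gives $\zeta\notin\iota(D)$ and $T_1\zeta\subseteq\iota(D)$. By (4),
$$\zeta\in\mathfrak m^{2n-1}\setminus\mathfrak m^{2n},\qquad \mathfrak m\zeta\subseteq\iota(D_{2n+1})\oplus T_{>2n+1}=\mathfrak m^{2n+1}.$$
So the initial form of $\zeta$ is a nonzero element of $G(\mathfrak m)$ killed by $G(\mathfrak m)_+$. Hence $\operatorname{depth}G(\mathfrak m)=0$. ∎
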